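\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Nc}{\mathcal N}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hbir}{h_{\mathrm{bir}}}

\begin{document}
\title{Entropy of twisted monomial maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hasselblatt and Propp proved that the topological entropy of a monomial map is at least the logarithm of the Mahler measure of its matrix, and hence at least its algebraic entropy. We let the coefficients of the map be driven by a second rational map and compute the largest topological entropy attained on a birational model. It is the logarithm of the largest dynamical degree when the driving map has large topological degree, and when it has zero algebraic entropy and acts on a variety with $\chi(\Oc)\ne0$, such as a projective space. When the driving map is a translation of an abelian variety we give an exact formula, and the value can be smaller. In particular, there is a birational map with positive algebraic entropy and zero topological entropy on every model. This disproves Friedland's conjecture that the Gromov--Yomdin formula holds on some model of every rational map. The conjecture also fails in the projective plane.
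\end{abstract}
\maketitle

\section{Introduction}
\subsection{Two entropies}
The algebraic entropy of a rational map is the exponential growth rate of the degrees of its iterates \cite{BV}. For a nonsingular $n$-by-$n$ integer matrix $A$, let $y\mapsto y^A$ be the monomial map of $T=(\C^*)^n$ whose $i$th component is $\prod_jy_j^{a_{ij}}$. Let $M(A)=\prod\max(1,|\xi|)$, the product being taken over the eigenvalues $\xi$ of $A$.

Hasselblatt and Propp \cite[Theorems 5.1 and 6.2]{HP} showed that this map has topological entropy at least $\log M(A)$ on $\CP^n$, and that its algebraic entropy is the logarithm of the spectral radius of $A$. They asked whether topological entropy dominates algebraic entropy for all rational maps.

Topological entropy is not a birational invariant, and a poor choice of compactification can hide all of it \cite{Gu1}. One should therefore consider its supremum $\hbir(f)$ over all birational models. If $\lambda(f)$ denotes the largest dynamical degree, then
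\begin{equation}\label{DS}
\hbir(f)\le\log\lambda(f)
\end{equation}
by a theorem of Dinh and Sibony \cite{DS}. Friedland conjectured that some model has topological entropy $\log\lambda(f)$ \cite{Fr1,Fr2}. This would settle the question of Hasselblatt and Propp affirmatively, up to the choice of model.

\subsection{Twisted monomial maps}
\begin{definition}
Let $g$ be a dominant rational self-map of a smooth complex projective variety $B$, and let $c=(c_1,\dots,c_n)$ be nonzero rational functions on $B$. The map
\begin{equation}\label{twist}
f(x,y)=\bigl(g(x),\,c(x)\,y^A\bigr)
\end{equation}
of $B\times T$ is a \emph{twisted monomial map} over $g$.
\end{definition}

Monomial maps arise when $B$ is a point. In general $\lambda(f)=\lambda(g)M(A)$, so the best possible extension of the theorem of Hasselblatt and Propp is the statement that
\begin{equation}\label{goal}
\text{some model of $f$ has topological entropy }\log\lambda(g)+\log M(A).
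\end{equation}

\subsection{Relations between the entropies}
We prove the following, for all $A$ and all $c$.
\begin{itemize}
\item Statement \eqref{goal} holds if $g$ has zero algebraic entropy and $\chi(\Oc_B)\ne0$, for instance if $g$ is any Cremona transformation of zero algebraic entropy (Theorem~\ref{zero}).
\item Statement \eqref{goal} holds if the topological degree of $g$ exceeds its other dynamical degrees (Theorem~\ref{large}).
\item If $g$ is a translation of an abelian variety with Zariski dense orbits, then $\hbir(f)$ is the contribution to $\log M(A)$ of the largest part of $A$ on which a certain linear cohomological equation is solvable (Theorem~\ref{trans}).
\end{itemize}
These results determine $\hbir(f)$ for every twisted monomial map over a curve.

The cohomological equation may have no solution. Let $\wp$ be the Weierstrass function of $E=\C/\Z[i]$. We show that for suitable $a\in E$ the birational map
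\begin{equation}\label{salem}
(x,y_1,y_2,y_3,y_4)\mapsto\Bigl(x+a,\ y_2,\ y_3,\ y_4,\ \wp(x)\frac{y_2y_3y_4}{y_1}\Bigr)
\end{equation}
has algebraic entropy $\log1.722\ldots$ and topological entropy \emph{zero on every model} (Corollary~\ref{null}). So Friedland's conjecture is false, and the condition on $\chi(\Oc_B)$ cannot be omitted.

The conjecture also fails on projective spaces. The map
\begin{equation}\label{plane}
(z,t)\mapsto\Bigl(z^2+\frac{t^2}{z^2},\ \frac t{1+t}\Bigr)
\end{equation}
of $\CP^2$ has algebraic entropy $\log4$, whereas $\hbir=\log2$ (Theorem~\ref{half}).

\section{Definitions}
\subsection{Models}
Let $f$ be a dominant rational self-map of a smooth projective variety $X$. Let $\Gamma(X)\subset X^{\N}$ be the closure of the set of orbits that avoid the indeterminacy set. The \emph{topological entropy} $\htop(f;X)$ is the entropy of the shift on $\Gamma(X)$. This agrees with the definition by separated sets \cite{Gu1,HNP}.

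A \emph{model} is a smooth projective variety $X'$ with a birational map to $X$, and $\hbir(f)=\sup_{X'}\htop(f;X')$. Passing to a factor does not increase entropy. Hence $\htop(f^k;X)\le k\htop(f;X)$. Likewise, if a dominant rational map semiconjugates $f$ to $f'$, then for each model of $f'$ there is a model of $f$ with at least as much entropy.

\subsection{Places}
Fix a countable algebraically closed field $K\subset\C$ over which the data are defined. A \emph{place} is a valuation of $K(X)$, trivial on $K$, together with a $K$-embedding of its residue field in $\C$. A place $z$ has an additive valuation $v_z$, and it assigns a value $\varphi(z)\in\CP^1$ to each $\varphi\in K(X)$.

The set $\Zc(X)$ of places is the inverse limit of the sets $X'(\C)$, as $X'$ ranges over the models defined over $K$. The image of a place in a model is its \emph{center}. The space $\Zc(X)$ is compact and metrizable, and the points of $X(\C)$ that are generic over $K$ form a dense subset of it.

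The formula $\varphi(fz)=(\varphi\circ f)(z)$ defines a continuous self-map of $\Zc(X)$. It is the inverse limit of the shifts on the spaces $\Gamma(X')$, so its entropy is the supremum of $\htop(f;X')$ over the models defined over $K$. Every model is defined over some $K$. By the variational principle, to bound $\hbir(f)$ from above it suffices to bound the entropies of the ergodic measures on $\Zc(X)$, for arbitrary $K$.

\subsection{Characters}
Let $f$ be as in \eqref{twist}, and write $f^k(x,y)=(g^k(x),c^{(k)}(x)y^{A^k})$. We treat $m\in\Z^n$ as a row vector, so that $y^m\circ f=c^my^{mA}$.

If $\Lambda\subset\Z^n$ is a subgroup with $\Lambda A\subset\Lambda$, the characters $y^m$ with $m\in\Lambda$ define a quotient torus $T_\Lambda$ and a factor $f_\Lambda$ of $f$ on $B\times T_\Lambda$. This factor is a twisted monomial map with matrix $A|\Lambda$.

Let $\Lambda_0$ be the set of integer vectors in the sum of the generalized eigenspaces whose eigenvalues are not roots of unity. Then $M(A|\Lambda_0)=M(A)$.

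\subsection{Degrees}
For an ample class $H$ on $X$ and $d=\dim X$, the \emph{dynamical degrees} are
\[
\lambda_p(f)=\lim_{N\to\infty}\bigl((f^N)^*H^p\cdot H^{d-p}\bigr)^{1/N}.
\]
They are birational invariants. The algebraic entropy is $\log\lambda_1(f)$, and $\lambda(f)=\max_p\lambda_p(f)$.

The $j$th dynamical degree of $y\mapsto y^A$ is $|\xi_1\cdots\xi_j|$, where the eigenvalues are listed by decreasing modulus \cite{FW,Li}. On each fiber, $f^N$ differs from $y\mapsto y^{A^N}$ by a translation. So the product formula of Dinh and Nguy\^en \cite{DN} gives
\[
\lambda_p(f)=\max_{i+j=p}\lambda_i(g)\,|\xi_1\cdots\xi_j|,\qquad\lambda(f)=\lambda(g)M(A).
\]
In view of \eqref{DS}, proving \eqref{goal} requires only a lower bound.

\section{Existing literature}
For holomorphic maps the equality $\htop=\log\lambda$ is due to Gromov \cite{Gr} and Yomdin \cite{Yo}. For monomial maps it follows from \cite{HP}, from \eqref{DS}, and from the computation of the dynamical degrees by Favre and Wulcan \cite{FW} and Lin \cite{Li}. This is the closest earlier result. Our lower bounds rest, as in \cite{HP}, on the compact torus in $T$. The degree growth of twisted maps, including monomial ones, is studied by Abboud and Xie \cite{AX}.

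Most other known cases of equality concern maps that are \emph{cohomologically hyperbolic}, in the sense that one dynamical degree exceeds all the others. See \cite{Gu2,DV}, and \cite{LZ} for a recent account. Guedj conjectured that equality holds for all such maps \cite{Gu1}. The map \eqref{twist} is not cohomologically hyperbolic if $A$ has an eigenvalue of modulus one, or if $\dim B>0$ and $\lambda_1(g)=1$. Neither is \eqref{plane}. So our counterexamples do not bear on Guedj's conjecture.

De Th\'elin \cite{DT} studied entropy on an inverse limit of blow-ups and related it to the supremum of the entropies of the blow-ups. The space $\Zc(X)$ serves the same purpose here. The map \eqref{plane} is modeled on examples of Favre and Rivera-Letelier \cite{FR}, who found rational maps over non-Archimedean fields whose entropy is smaller than the logarithm of their degree.

\section{Examples}
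The following examples illustrate the proofs and are not used in them. The vector $u=\log|y|\in\R^n$ evolves by the affine rule
\begin{equation}\label{affine}
u\mapsto Au+\log|c(x)|.
\end{equation}
The arguments of the $y_i$ produce entropy $\log M(A)$, but on $B\times(\CP^1)^n$ they can be observed only while $u$ stays bounded.

\begin{example}[A moving torus]
Under $(x,y)\mapsto(x+1,xy^2)$ the base point tends to infinity, and angle doubling takes place near the circle $|y|=1/|x|$, which shrinks to a point. In the coordinate $Y=xy$ the map becomes $(x,Y)\mapsto(x+1,(1+1/x)Y^2)$, and there is an invariant circle over $x=\infty$. Theorem~\ref{zero} finds such a change of coordinates in general.
\end{example}

\begin{example}[Resonance]
Suppose that $A$ has an eigenvalue $\xi$ of modulus one that is not a root of unity. The corresponding component of \eqref{affine} is a forced oscillator. If the forcing has a component of frequency $\xi$, then $u$ spirals out to infinity in an irrational plane.

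Over an expanding base one can steer the orbit so as to prevent this (Theorem~\ref{large}). Over a rotation of $\CP^1$ one can work at a fixed point instead. Over a minimal translation of an elliptic curve neither remedy is available.
\end{example}

\section{Topological entropy}
Throughout this section $f$ is the map \eqref{twist}.

\subsection{Two reductions}
\begin{lemma}\label{torus}
Let $X=B\times(\CP^1)^n$. Suppose that the shift on $\Gamma(X)$ preserves a probability measure $\nu$ carried by the sequences $(x_j,y_j)$ with all $y_j\in T$. If the projection of $\nu$ to $\Gamma(B)$ has entropy $h$, then $\htop(f;X)\ge h+\log M(A)$.
\end{lemma}
\begin{proof}
The compact torus acts on $\Gamma(X)$ by $\theta\cdot(x_j,y_j)_j=(x_j,\theta^{A^j}y_j)_j$. The average of $\nu$ under this action is shift-invariant. With this measure the shift is a skew product over the quotient by the torus, and the quotient has entropy at least $h$.

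The fibers carry Haar measure, and the fiber maps are the toral endomorphism $A$ followed by translations. So the Bowen balls in a fiber are translates of those of $A$. Their measures decay at the exponential rate $\log M(A)$ \cite{Bo}, and the fiber entropy is at least this number. The Abramov--Rokhlin formula \cite{AR,LW} gives the result.
\end{proof}

\begin{lemma}\label{cyclo}
For every $g$ we have $\hbir(f)=\hbir(f_{\Lambda_0})$.
\end{lemma}
\begin{proof}
Write $B\times T=X_0\times T'$ with $X_0=B\times T_{\Lambda_0}$. By Bowen's inequality \cite[Theorem 17]{Bo}, it suffices to show that each fiber of $\Zc(B\times T)\to\Zc(X_0)$ has zero entropy.

Fix $\varphi_1,\dots,\varphi_s\in K(B\times T)$ and $\varepsilon>0$. Let $\Phi_N$ be the rational map to $(\CP^1)^{sN}$ with components $\varphi_i\circ f^j$, $0\le j<N$. The powers of $A$ grow polynomially on $\Z^n/\Lambda_0$. So on a generic fiber $\{b\}\times T'$ the degrees of these components are bounded by a polynomial in $N$. By B\'ezout's theorem the same holds for the volume of the image of the fiber. Lelong's lower bound for volumes, applied as in \cite{Gr}, shows that this image is covered by $C_\varepsilon N^C$ balls of radius $\varepsilon$ in the sup metric, uniformly in $b$.

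Choose a model $X_0'$ over which the closure of the image of $(b,y')\mapsto(b,\Phi_N(b,y'))$ is flat. Its projection to $X_0'$ is open, so every fiber is a Hausdorff limit of generic fibers and satisfies the same covering bound. The image under $\Phi_N$ of a fiber of $\Zc(B\times T)\to\Zc(X_0)$ lies in one of these fibers.
\end{proof}

\subsection{Bases of zero algebraic entropy}
\begin{theorem}\label{zero}
Suppose that $g$ has zero algebraic entropy, and that $\chi(\Oc_B)\neq0$ or $g$ has finite order. Then some model of $f$ has topological entropy $\log M(A)=\log\lambda(f)$.
\end{theorem}
\begin{proof}
Let $d=\dim B$. Since $\lambda_p(g)\le\lambda_1(g)^p=1$, the map $g$ is birational and $\lambda(g)=1$.

\emph{Step 1: some iterate of $g$ fixes a place.} This is clear if $g$ has finite order. Otherwise put
\[
L_k=\sum_q(-1)^q\operatorname{tr}\bigl((g^k)^*\mid H^{0,q}(B)\bigr).
\]
The space $H^{0,q}$ is conjugate to the space of holomorphic $q$-forms, on which birational maps act functorially. So $L_k$ is independent of the model and is a signed sum of $k$th powers of nonzero numbers. As $L_0=\chi(\Oc_B)\ne0$, there is $k\ge1$ with $L_k\ne0$.

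On every model $B'$ the closed graph of $g^k$ meets the diagonal $\Delta$, by the usual proof of the holomorphic Lefschetz formula \cite[\S3.4]{GH}. Indeed, consider the component of the current $[\Delta]$ that has holomorphic degree $d$ in the first factor. It is $\bar\partial$-closed and supported on $\Delta$, and a smooth representative of its Dolbeault class has integral $\pm L_k$ over the graph. This representative is $\bar\partial$-exact off $\Delta$, so the integral would vanish if the graph missed $\Delta$.

Hence the set of places $b$ such that $b$ and $g^kb$ have the same center on $B'$ is nonempty. These sets are closed and decrease as $B'$ is blown up. By compactness some place $b$ is fixed by $g^k$.

\emph{Step 2: the action on the value group.} Let $v=v_b$, and let $G$ be its value group tensored with $\Q$. Then $\dim_\Q G\le d$, and the rule $\sigma(v(\varphi))=v(\varphi\circ g^k)$ defines a linear map of $G$. We claim that $\sigma$ and $A^k|\Lambda_0$ have no common eigenvalue.

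Otherwise their characteristic polynomials share an irreducible factor. By Kronecker's theorem this factor has a root $\xi$ with $|\xi|>1$. Choose a $\Q$-linear map $\ell\colon G\to\C$ with $\ell\sigma=\xi\ell$ and a function $\varphi$ with $\ell(v(\varphi))\ne0$. Choose $s$ with $|\xi|^s\ge2$. The $2^N$ functions
\[
\prod_{j\in J}\varphi\circ g^{ksj},\qquad J\subset\{0,\dots,N-1\},
\]
have distinct values under $\ell\circ v$, so they are linearly independent.

They are all sections of $\Oc_B(D_N)$, where $D_N$ is the sum of the polar divisors of the $N$ factors. Since $\lambda_1(g)=1$, the degree of $D_N$ in a fixed projective embedding is $e^{o(N)}$. A nonzero section vanishes to order at most $\deg D_N$ at a given point. So the space of sections has dimension at most $\binom{\deg D_N+d}{d}=e^{o(N)}$, a contradiction.

\emph{Step 3: new coordinates.} By Step 2, the linear operator $\rho\mapsto\sigma\circ\rho-\rho(\,\cdot\,A^k)$ on $\operatorname{Hom}(\Lambda_0,G)$ is invertible. So there is $\rho$ such that
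\[
v\bigl((c^{(k)})^m\bigr)+\sigma\rho(m)-\rho(mA^k)=0\qquad(m\in\Lambda_0).
\]
For a suitable integer $e\ge1$, the restriction of $\rho$ to $\Lambda=e\Lambda_0$ has the form $v\circ r$ for a homomorphism $r\colon\Lambda\to K(B)^*$. In the coordinates $Y^m=r(m)y^m$, $m\in\Lambda$, the map $f_\Lambda^k$ reads
\[
(x,Y)\mapsto\bigl(g^k(x),\tilde c(x)Y^{A^k}\bigr),\qquad
\tilde c^{\,m}=(c^{(k)})^m\,\frac{r(m)\circ g^k}{r(mA^k)}.
\]
Each $\tilde c^{\,m}$ has valuation zero, so $\tilde c(b)\in T_\Lambda$. Since $1$ is not an eigenvalue of $A^k|\Lambda$, there is $Y_*\in T_\Lambda$ with $\tilde c(b)Y_*^{A^k}=Y_*$.

Let generic points $x$ tend to $b$ in $\Zc(B)$. Then $\tilde c(g^{kj}x)\to\tilde c(b)$ for each $j$. So the orbit of $(x,Y_*)$ tends to a constant sequence with fiber coordinate $Y_*$. Lemma~\ref{torus}, applied to the point mass at this sequence, gives a model of $f_\Lambda^k$ with entropy at least $k\log M(A)$. Hence some model of $f$ has entropy at least $\log M(A)$.
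\end{proof}

\subsection{Bases of large topological degree}
\begin{theorem}\label{large}
Suppose that $\dim B\ge1$ and that the topological degree $D$ of $g$ exceeds its other dynamical degrees. Then some model of $f$ has topological entropy $\log D+\log M(A)=\log\lambda(f)$.
\end{theorem}

The difficulty lies in the eigenvalues of modulus one. We keep the corresponding part of \eqref{affine} bounded by devoting a small fraction of the time to steering. The idea is that of controllability of linear systems with bounded inputs.

Let $\Sigma=\{0,\dots,q-1\}^{\N}$, and write $sx$ for the sequence $x$ preceded by the symbol $s$. A word $s_1\dots s_L$ determines points $x_0=000\ldots$ and $x_j=s_jx_{j-1}$.

\begin{lemma}\label{control}
Let $Q$ be an automorphism of a finite-dimensional real vector space whose eigenvalues have modulus one and are not roots of unity. Let $\varphi$ be a H\"older map from $\Sigma$ to this space, and let $0<\delta<1/2$. There are $R>0$ and a vector $u_0$ such that, for infinitely many $L$, at least $q^{(1-2\delta)L}$ words of length $L$ have the following property: the sequence $u_j=Qu_{j-1}+\varphi(x_j)$ satisfies $|u_j|\le R$ for all $j\le L$.
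\end{lemma}
\begin{proof}
After translating $u$ we may assume that $\varphi(x_0)=0$. Continue a word $w$ by zeros and put $I(w)=\sum_{j\ge1}Q^{-j}\varphi(x_j)$. The powers of $Q^{\pm1}$ grow polynomially and $\varphi$ is H\"older. So the series converges, and there is $\vartheta<1$ such that, uniformly in the words,
\begin{gather}
u_j=Q^j\bigl(u_0+I(s_1\dots s_j)\bigr)+O(1),\label{c1}\\
I(ww')=I(w)+Q^{-|w|}\bigl(I(w')+O(\vartheta^{l})\bigr)\quad\text{if $w$ ends in $l$ zeros.}\label{c2}
\end{gather}
Let $W$ be the span of the vectors $I(w)$. It is $Q$-invariant because $I(0w)=Q^{-1}I(w)$. By \eqref{c1} it suffices to take $u_0\in W$ and keep $\tilde u_j=Q^j(u_0+I(s_1\dots s_j))\in W$ bounded. We may assume that $W\neq0$.

Write $Q|W=Se^{\Nc}$, where $S$ is semisimple, $\Nc$ is nilpotent, and the two commute. Give $W$ an $S$-invariant Euclidean norm. The Jordan form yields an $S$-invariant decomposition $W=W_0\oplus W_1\oplus\cdots$ with $\Nc W_i=W_{i+1}$. Let $\Delta_N$ act on $W_i$ as multiplication by $N^{-i}$. Then
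\[
\Delta_NQ^j=S^je^{j\Nc/N}\Delta_N,
\]
and as $N\to\infty$ the map $\Delta_N$ tends to the projection $\Pi$ onto $W_0$.

The set of vectors $\Pi I(w)$ spans $W_0$ and is stable under $S^{-1}$. Along an orbit of $S^{-1}$ a linear form is almost periodic with mean zero, so it vanishes if it is nonnegative. Thus this set lies in no half-space. There are therefore $\rho>0$ and a finite set $\mathcal W$ of words such that the convex hull of $\Pi I(\mathcal W)$ contains the ball of radius $\rho$ about $0$ in $W_0$.

Take $l$ large, and put $N=l^2$ and $J=\lfloor\delta l\rfloor$. We concatenate blocks of length $N$. A block consists of a free word of length $N-(J+1)l$, then $l$ zeros, and then $J$ slots of length $l$. The $i$th slot from the end holds a word $w_i\in\mathcal W$ followed by zeros. By \eqref{c2}, a block transforms $p=J^{-1}\Delta_N\tilde u$ into
\begin{equation}\label{block}
S^Ne^{\Nc}p+\beta+\frac1J\sum_{i=1}^JS^{il}e^{i\Nc/l}\,\Pi I(w_i)+o(1).
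\end{equation}
Here $\beta$ depends only on the free word, and the error tends to zero as $l\to\infty$, uniformly in all choices.

Call the sum in \eqref{block}, with its factor $1/J$, the \emph{control}. The support function of the convex hull of the controls, at a linear form $\ell$, is at least
\[
\frac\rho J\sum_{i=1}^J\bigl\|\ell\circ e^{i\Nc/l}|W_0\bigr\|,
\quad\text{which tends to}\quad
\frac\rho\delta\int_0^\delta\bigl\|\ell\circ e^{t\Nc}|W_0\bigr\|\,dt
\]
uniformly for $\|\ell\|=1$. The limit is positive because $W_0$ generates $W$ under $\Nc$. So for large $l$ the hull contains a ball about $0$ whose radius $r$ is independent of $l$. Every point of the hull is within $O(J^{-1/2})$ of a control, as one sees by choosing the $w_i$ independently at random with suitable means.

The vectors $\beta$ are bounded by a power of $N$. By the pigeonhole principle, for large $l$ there are a vector $\beta_*$ and at least $q^{(1-2\delta)N}$ free words with $|\beta-\beta_*|\le1/N$. We use only these words.

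Since $1$ is not an eigenvalue of $S^N$, the map $p\mapsto S^Ne^{\Nc}p+\beta_*$ has a fixed point $p_*$. Start at $p_*$. Suppose that $|p-p_*|\le r/\|e^{\Nc}\|$ at the beginning of a block. Then some control cancels $S^Ne^{\Nc}(p-p_*)$ up to $o(1)$. If $l$ is large enough, the same inequality therefore holds at the end of the block, whichever free word is used. Fixing such an $l$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{large}]
We may replace $f$ by its factor $f_{\Lambda_0}$, and so assume that no eigenvalue of $A$ is a root of unity. Let $V\subset B$ be a hypersurface containing the indeterminacy and critical sets of $g$ and the zeros and poles of $c$.

By Guedj's theorem \cite{Gu2}, $g$ has a mixing invariant measure $\mu$ with $g^*\mu=D\mu$. It integrates $\log\operatorname{dist}(\cdot,V)$, and its Lyapunov exponents are positive. We extract a full shift by the method of Briend and Duval \cite{BD}.

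There is $\gamma>0$ with the following property \cite{DD,Gu2}. Along almost every backward orbit $(x_{-j})$, the inverse branches of the maps $g^j$ are all defined on a ball of some radius $r$ about $x_0$ and are $Ce^{-\gamma j}$-Lipschitz for some $C$. The ergodic theorem gives $\operatorname{dist}(x_{-j},V)\ge e^{-o(j)}$. So after we decrease $r$, the images of these branches avoid $V$.

Fix $r$ and $C$ that work on a set $\Omega$ of backward orbits of positive measure. Choose a coordinate ball $U$, whose double $2U$ has diameter less than $r$, such that $\Omega\cap\{x_0\in U\}$ has positive measure. By mixing, the part of this set where $x_{-k}\in U$ has measure at least some $\kappa>0$ for all large $k$. Each inverse branch of $g^k$ accounts for measure at most $D^{-k}$. So for large $k$ there are $q\ge\kappa D^k$ branches that contract $2U$ into a compact subset of itself, with all intermediate images avoiding $V$. They define a H\"older embedding $\pi\colon\Sigma\to B$ with $g^k(\pi(sx))=\pi(x)$.

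Over $\pi(\Sigma)$, a backward step of $f^k$ changes $u=\log|y|$ into
\[
A^{-k}\bigl(u-\log|c^{(k)}(\pi(sx))|\bigr).
\]
Split $\R^n$ into the stable, central and unstable subspaces of $A$. Along any finite word the stable and unstable components have solutions bounded independently of the word: set each equal to zero at the appropriate end. Lemma~\ref{control} applies to the central component. For infinitely many $L$ we obtain $q^{(1-2\delta)L}$ orbit segments of $f^k$ of length $L$, along which $\log|y|$ is uniformly bounded and whose projections to $B$ are uniformly separated.

Let $X=B\times(\CP^1)^n$, and take a limit of the averaged empirical measures of these segments. By the proof of the variational principle \cite[Theorem 8.6]{Wa}, the limit satisfies the hypothesis of Lemma~\ref{torus} for $f^k$, with $h\ge(1-2\delta)\log q$. Hence
\[
k\htop(f;X)\ge(1-2\delta)\log(\kappa D^k)+k\log M(A).
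\]
Let $\delta\to0$ and $k\to\infty$.
\end{proof}

\subsection{Translations}
Now let $B$ be an abelian variety and $g(x)=x+a$, where $\Z a$ is Zariski dense. The ergodic measures of $g^k$ are the Haar measures on its orbit closures. Each component of such a closure is a Zariski dense real-analytic torus, so these measures give no mass to proper subvarieties.

\begin{definition}
Let $k\ge1$, and let $\Lambda\subset\Z^n$ be a subgroup with $\Lambda A^k\subset\Lambda$. The pair $(k,\Lambda)$ is \emph{solvable} if there are an orbit closure $O$ of $g^k$ and a measurable map $x\mapsto u_x$ from $O$ to $\operatorname{Hom}(\Lambda,\R)$ such that
\begin{equation}\label{cohom}
u_{x+ka}(m)=u_x(mA^k)+\log\bigl|c^{(k)}(x)^m\bigr|
\end{equation}
for all $m\in\Lambda$ and almost all $x\in O$.
\end{definition}

\begin{theorem}\label{trans}
For a twisted monomial map over such a translation,
\[
\hbir(f)=\max\Bigl\{\tfrac1k\log M(A^k|\Lambda):(k,\Lambda)\text{ is solvable}\Bigr\},
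\]
and this value is attained on some model.
\end{theorem}
\begin{proof}
The numbers on the right are partial sums of the terms $\log\max(1,|\xi_i|)$, so the maximum exists. If $(k,\Lambda)$ is solvable, the Haar measures on the tori $\log|y|=u_x$ combine with the Haar measure of $O$ to give an invariant measure for the factor of $f^k$ on $B\times T_\Lambda$. Lemma~\ref{torus} then gives a model of $f$ with entropy at least $\frac1k\log M(A^k|\Lambda)$.

For the upper bound, Lemma~\ref{cyclo} allows us to assume that no eigenvalue of $A$ is a root of unity. Take an ergodic measure on $\Zc(B\times T)$, and put
\[
\Lambda(z)=\{m\in\Z^n:v_z(y^m)=0\}.
\]
This is a saturated subgroup, and $\Lambda(fz)=\{m:mA\in\Lambda(z)\}$. There are only countably many subgroups, so by ergodicity $\Lambda(z)$ almost surely runs through a finite cycle. Let $k$ be its length and let $\nu$ be an ergodic component for $F=f^k$. Then $\Lambda(z)$ is $\nu$-almost everywhere equal to a fixed $\Lambda$ with $\Lambda A^k\subset\Lambda$, and $h_\nu(F)$ is $k$ times the entropy of the original measure. We show that $(k,\Lambda)$ is solvable and that $h_\nu(F)\le\log M(A^k|\Lambda)$.

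\emph{Step 1: solvability.} Almost every place has a center in $B\times T_\Lambda$, and the projection of $\nu$ to $B$ is the Haar measure on an orbit closure $O$. Let $\rho_x$ be the conditional distribution of $\log|y|\in\operatorname{Hom}(\Lambda,\R)$ given $x$. As $g$ is invertible, $\rho_{x+ka}$ is the image of $\rho_x$ under the affine map in \eqref{cohom}.

Choose $x$ at random and take the difference of two independent samples from $\rho_x$. Its distribution is invariant under $A^k$. By Poincar\'e recurrence it is carried by the real subspace $E_0$ spanned by the eigenvectors with eigenvalues of modulus one. So almost every $\rho_x$ is carried by a coset of $E_0$.

Give $E_0$ an $A^k$-invariant Euclidean norm. For any $w_0$ in this coset, the function
\[
u\mapsto\int\Bigl(\sqrt{1+|w-u|^2}-\sqrt{1+|w-w_0|^2}\Bigr)\,d\rho_x(w)
\]
on the coset is finite, proper and strictly convex. Its minimum point $u_x$ is independent of $w_0$, is measurable in $x$, and satisfies \eqref{cohom}.

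\emph{Step 2: the other characters cannot be rescaled.} Let $K_\Lambda=K(B\times T_\Lambda)$. We claim that for almost every $z$,
\begin{equation}\label{indep}
v_z(y^m)\ne v_z(\psi)\qquad\text{for all $m\notin\Lambda$ and }\psi\in K_\Lambda^*.
\end{equation}

Pass to the natural extension, whose points are sequences $(z_j)_{j\in\Z}$ with $z_{j+1}=Fz_j$. Take one copy of $K(B\times T)$ for each $j$, and embed the $(j+1)$st copy in the $j$th by $F^*$. Write $\varphi_{[j]}$ for the function $\varphi$ in the $j$th copy. The valuations $v_{z_j}$ combine to give a valuation $v$ on the union of the copies.

Let $R_j\subset K_\Lambda$ be the local ring of the center of $z_j$ on $B\times T_\Lambda$. Almost surely the base points avoid the zeros and poles of $c^{(k)}$, so the induced map of $B\times T_\Lambda$ is \'etale at every center. Hence each inclusion $R_{j+1}\to R_j$ is flat and local, and the maximal ideal of $R_{j+1}$ generates that of $R_j$. The union $R$ of such a chain of Noetherian local rings is Noetherian \cite[$0_{\mathrm{III}}$, 10.3.1.3]{EGA}. Since $v\ge0$ on $R$, the set $v(R\setminus\{0\})$ is well ordered. Indeed, a strictly decreasing sequence of values would give a strictly increasing chain of ideals.

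Fix $m\in\Z^n$ and $\alpha,\beta\in K_\Lambda^*$. Let $\mathcal R$ be the set of $j$ such that $\alpha,\beta\in R_j$ and $v_{z_j}(y^m)=v_{z_j}(\alpha/\beta)$. Label each $j\in\mathcal R$ by the pair $(v(\alpha_{[j]}),v(\beta_{[j]}))$. The labels are well ordered lexicographically.

If some label occurs exactly once, the least such label singles out an integer $j$. This choice is measurable and equivariant under the shift, so it can be made only on a null set. Thus almost surely every label that occurs is repeated.

Now suppose that $i<j$ have the same label. Then $v((y^m)_{[i]})=v((y^m)_{[j]})$, which says that $m(A^{k(j-i)}-I)\in\Lambda$. The matrix $A^{k(j-i)}-I$ is nonsingular and preserves the saturated subgroup $\Lambda$, so $m\in\Lambda$. Therefore $\mathcal R$ is almost surely empty if $m\notin\Lambda$. There are countably many triples $(m,\alpha,\beta)$, and every $\psi$ is a quotient of elements of $R_0$. This proves \eqref{indep}.

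\emph{Step 3: the other characters add no entropy.} Let $z'$ be the restriction of $z$ to $K_\Lambda$, and let $\nu'$ be its distribution. Choose a complement $\Lambda'$ of $\Lambda$ in $\Z^n$.

Every $\varphi\in K(B\times T)$ is a quotient of two finite sums $\sum_{m\in\Lambda'}\psi_my^m$ with $\psi_m\in K_\Lambda$. By \eqref{indep} each sum has a unique term of least valuation, and $\varphi(z)$ is the value of the quotient of these two terms. This value is $0$ or $\infty$ if their exponents differ, and it depends only on $z'$ if they agree. So $z$ is almost surely determined by $z'$ and the signs of the nonzero quantities $v_z(\psi y^m)$, where $\psi\in K_\Lambda^*$ and $m\notin\Lambda$.

Let $\mathcal P$ be the partition defined by $s$ of these signs. The partition $\bigvee_{j<N}F^{-j}\mathcal P$ is defined by $sN$ signs of the same kind. Among any $n+1$ exponents $m_i$ there is a nontrivial integer relation $\sum e_im_i=0$, and then the sign of $\sum e_iv_z(\psi_iy^{m_i})$ is determined by $z'$. So for fixed $z'$, no $n+1$ of the signs take all $2^{n+1}$ possible patterns. By the Sauer--Shelah lemma \cite{Sa}, the $sN$ signs take only $O(N^n)$ patterns for fixed $z'$.

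The entropy of $\nu$ relative to $\nu'$ is therefore zero. The Abramov--Rokhlin formula, together with \eqref{DS} for the map on $B\times T_\Lambda$, gives $h_\nu(F)=h_{\nu'}(F)\le\log M(A^k|\Lambda)$.
\end{proof}

\begin{corollary}\label{hyp}
Over such a translation, \eqref{goal} holds if every eigenvalue of $A$ of modulus one is a root of unity. This is always the case when $n\le3$.
\end{corollary}
\begin{proof}
Replacing $f$ by $f_{\Lambda_0}$, we may assume that $A$ is hyperbolic. By Fubini's theorem $\varphi=\log|c|$ is integrable on some orbit closure. Let $\varphi^s$ and $\varphi^u$ be its stable and unstable components. The series
\[
u_x=\sum_{j\ge1}A^{j-1}\varphi^s(x-ja)-\sum_{j\ge0}A^{-j-1}\varphi^u(x+ja)
\]
converges almost everywhere there and solves \eqref{cohom} with $k=1$. The last assertion holds because an algebraic integer of modulus one and degree at most three is a root of unity.
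\end{proof}

\subsection{Curves}
\begin{corollary}
Let $B$ be a curve. If $g$ is a translation of infinite order on an elliptic curve, then $\hbir(f)$ is given by Theorem~\ref{trans}. In all other cases some model of $f$ has topological entropy $\log\deg g+\log M(A)=\log\lambda(f)$.
\end{corollary}
\begin{proof}
Theorem~\ref{large} applies if $\deg g\ge2$. If $g$ is an automorphism, Theorem~\ref{zero} applies unless $B$ has genus one and $g$ has infinite order. In that case $g$ is a translation with Zariski dense orbits.
\end{proof}

\section{Counterexamples}
\subsection{Zero entropy on every model}
The condition on $A$ in Corollary~\ref{hyp} is optimal.

\begin{theorem}\label{res}
Let $B$ be an abelian variety. Let $\ell\in\C^n$ be a row vector with $\ell A=\xi\ell$, where $|\xi|=1$ and $\xi$ is not a root of unity. Suppose that $\varphi=\sum\ell_i\log|c_i|$ is unbounded. Then there is a residual set of $a\in B$ for which
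\[
f(x,y)=(x+a,c(x)y^A)
\]
satisfies $\hbir(f)<\log M(A)$. If every positive power of $A$ has irreducible characteristic polynomial, then $\hbir(f)=0$ for these $a$.

The set contains every $a$ such that $\Z a$ is dense in $B$ and $\eta(a)=\xi$ for a character $\eta$ of the real torus $B$ with $\int\varphi\bar\eta\ne0$.
\end{theorem}
\begin{proof}
Call the points in the last sentence \emph{resonant}. We first check that they are dense. The function $\varphi$ is integrable and unbounded, so infinitely many of its Fourier coefficients are nonzero. The corresponding level sets $\{\eta=\xi\}$ have dense union. As $\xi$ is not a root of unity, no component of such a level set lies in the kernel of a nontrivial character. So the points $a$ with $\Z a$ dense are dense in each level set.

Put $S_N(a,x)=\sum_{j<N}\xi^{-j}\varphi(x+ja)$. Let $U_R$ be the set of $a$ such that, for some $N$, the inequality $|S_N(a,x)|>R$ holds on a set of $x$ of Haar measure greater than $1/2$. This set is open because translation is continuous in $L^1$. For resonant $a$ we have
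\[
S_N(a,x)=\eta(x)\sum_{j<N}(\varphi\bar\eta)(x+ja),
\]
which tends to infinity almost everywhere by the ergodic theorem. So $U_R$ contains all resonant points. Our residual set consists of the points of $\bigcap_{R\in\N}U_R$ for which $\Z a$ is dense.

Take such a point $a$, and suppose that $(k,\Lambda)$ is solvable with $\ell\in\Lambda\otimes\C$. The only orbit closure of $g^k$ is $B$. When $k$ divides $N$, equation \eqref{cohom} gives
\[
u_{x+Na}(\ell)=\xi^Nu_x(\ell)+\xi^{N-1}S_N(a,x).
\]
So the functions $S_N(a,\cdot)$ with $k\mid N$ are bounded in probability. Any other $S_N$ differs from one of these by fewer than $k$ terms, so the whole sequence is bounded in probability. This contradicts $a\in\bigcap_RU_R$.

Thus $\ell\notin\Lambda\otimes\C$ for every solvable pair. Then $\xi^k$ is an eigenvalue of $A^k$ on $\Q^n/(\Lambda\otimes\Q)$, and Kronecker's theorem gives $M(A^k|\Lambda)<M(A^k)$. If $A^k$ has irreducible characteristic polynomial, then $\Lambda=0$. Now apply Theorem~\ref{trans}.
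\end{proof}

The polynomial $t^4-t^3-t^2-t+1$ is irreducible. Its roots are the Salem number $\tau=1.722\ldots$, its reciprocal, and a pair $e^{\pm2\pi i\theta}$ with $\theta$ real and irrational.

\begin{corollary}\label{null}
Let $a=\theta+i\theta'$, where $\theta'\in\R$ and $1,\theta,\theta'$ are linearly independent over $\Q$. Then the birational map \eqref{salem} has algebraic entropy $\log\tau>0$, and its topological entropy is zero on every model.
\end{corollary}
\begin{proof}
Here $A$ is the companion matrix of the polynomial above, so $\lambda_1(f)=\tau$. The eigenvalues of $A^k$ are distinct and Galois conjugate, so its characteristic polynomial is irreducible. An eigenvector $\ell$ for $\xi=e^{2\pi i\theta}$ has $\ell_4\ne0$, so we may take $\varphi=\log|\wp|$.

The function $\wp$ has a double pole at $0$ and a double zero at $(1+i)/2$. Hence the Laplacian of $\varphi$ is $4\pi(\delta_{(1+i)/2}-\delta_0)$. For $\eta(x)=e^{2\pi i\operatorname{Re}x}$ this gives $\int\varphi\bar\eta=2/\pi$. Finally, $\eta(a)=\xi$ and $\Z a$ is dense, so Theorem~\ref{res} applies.
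\end{proof}

\subsection{The projective plane}
\begin{theorem}\label{half}
The map $f$ in \eqref{plane} has algebraic entropy $\log4$, and
\[
\htop(f;\CP^2)=\hbir(f)=\log2.
\]
\end{theorem}

By Lemma~\ref{cyclo}, the product of $f$ with an identity map has the same value of $\hbir$. So the algebraic entropy can be twice $\hbir$ on every $\CP^d$ with $d\ge2$.

A birational map of smooth projective surfaces over $K$ is regular outside finitely many $K$-points. Consequently a place of a surface is determined by its center on a given model, unless this center is a $K$-point.

\begin{lemma}\label{germ}
Let $F$ be a dominant rational self-map of a surface, and let $\nu$ be an ergodic measure on its places. Suppose that the projection of $\nu$ to some model is carried by a periodic orbit along which $F$ is locally biholomorphic. Then $h_\nu(F)=0$.
\end{lemma}
\begin{proof}
If the orbit does not consist of $K$-points, then $\nu$ has finite support. Otherwise blow up the orbit. The lifted map is locally biholomorphic along the exceptional lines and permutes them by M\"obius transformations. So the projection of $\nu$ to the new model has zero entropy.

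If this projection gives no mass to the $K$-points, it is isomorphic to $\nu$ and we are done. If it does, then by ergodicity it is carried by a periodic orbit, and we repeat the construction. Should the process never stop, the birational map to any given model becomes regular along the orbit after finitely many steps. Then $\nu$ is an inverse limit of periodic orbits, and again its entropy is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{half}]
The map has degree $4$ on the fibers of $t$ and degree $1$ on the base. So $\lambda_1(f)=4$ by the product formula \cite{DN}. It is holomorphic near the circle $\{t=0,\ |z|=1\}$ and doubles angles there, so $\htop(f;\CP^2)\ge\log2$.

Let $\nu$ be an ergodic measure on $\Zc(\CP^2)$. We must show that $h_\nu(f)\le\log2$. The only invariant probability measure of $t\mapsto t/(1+t)$ is the point mass at $0$. So the valuation $v$ of almost every place satisfies $v(t\circ f)=v(t)>0$. Put
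\[
r=\inf\{p/q:\ p,q\in\Z,\ q>0,\ q\,v(z)\le p\,v(t)\}\in[-\infty,\infty].
\]
Then $r\circ f=\min(2r,2-2r)$ if $r\ne1/2$, and $r\circ f\ge1$ if $r=1/2$. The value $1/2$ never recurs, and neither do the values outside $[0,1]\cup\{-\infty\}$. So almost surely either $r=-\infty$, or $r$ lies in $[0,1]\setminus\{1/2\}$ and evolves by the tent map.

If $r$ is $-\infty$ or irrational, then distinct monomials in $z$ and $t$ have distinct valuations, whose order is determined by $r$. So $r$ determines the place. In this case $h_\nu(f)\le\log2$, the entropy of the tent map.

Otherwise $r$ is almost surely rational and runs through a cycle, say of length $k$. Replace $\nu$ by an ergodic component for $f^k$, so that $r$ is a constant $p/q$ in lowest terms. It remains to show that $h_\nu(f^k)\le k\log2$.

Choose integers $\alpha,\beta$ with $\alpha p+\beta q=1$, and use the coordinates $\zeta=z^qt^{-p}$ and $s=z^\alpha t^\beta$. Then $v(s)>0$, and $|v(\zeta)|$ is smaller than every positive rational multiple of $v(s)$. If $v(\zeta)\ne0$, its sign determines the order of all monomials and hence the place. If this happens with positive probability, then $\nu$ is atomic and has zero entropy. So we may assume that almost every center lies on the curve $\{s=0,\ \zeta\in\C^*\}$.

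Give $z$ and $t$ the weights $p$ and $q$. At each of the $k$ steps one of the two terms of $z^2+t^2/z^2$ has strictly smaller weight than the other. So near this curve $f^k$ is holomorphic and has the form
\[
(\zeta,s)\mapsto\bigl(\zeta^{\pm2^k}(1+O(s)),\ s\,\zeta^e(1+O(s))\bigr)
\]
for some integer $e$. In particular it is locally biholomorphic along the curve.

If the projection of $\nu$ to the curve has no atoms, it is isomorphic to $\nu$ and has entropy at most $k\log2$. If it has an atom, it is carried by a periodic orbit, and Lemma~\ref{germ} gives entropy zero.
\end{proof}

\section{Comments and open questions}
The map of Corollary~\ref{null} lives on a variety that is ruled but not rational. By Theorem~\ref{zero}, no twisted monomial map over a Cremona transformation of zero algebraic entropy behaves in this way. We do not know whether other maps of projective space do.

\begin{question}
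Does every rational self-map of $\CP^d$ with positive algebraic entropy have positive topological entropy on some model? For $d=2$, is the algebraic entropy always at most $2\hbir$?
\end{question}

Our theorems do not cover bases of saddle type.

\begin{question}
Does \eqref{goal} hold whenever $g$ is cohomologically hyperbolic?
\end{question}

Finally, Theorem~\ref{trans} turns the computation of entropy into a small divisor problem, and Theorem~\ref{res} treats only a residual set of translations.

\begin{question}
Does the map \eqref{salem} have $\hbir=0$ for almost every $a$?
\end{question}

\end{document}
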